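# Expansive diffeomorphisms of simply connected manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge6$ we construct a closed simply connected manifold with a robustly expansive (quasi-Anosov) diffeomorphism. For $n\ge7$, every finitely presented group is the fundamental group of a closed $n$-manifold with such a diffeomorphism. We also show that an expansive homeomorphism need not minimize entropy in its isotopy class.

## 1. Introduction

A homeomorphism $f$ of a compact metric space is *expansive* if there is $\delta>0$ such that $\sup_{k\in\mathbb Z}d(f^kx,f^ky)>\delta$ whenever $x\neq y$. A diffeomorphism of a closed manifold is *quasi-Anosov* if no nonzero tangent vector has a bounded $Df$-orbit. Mañé proved that the quasi-Anosov diffeomorphisms form the $C^1$-interior of the expansive ones [M1]. They are also exactly the dynamics on closed manifolds that occur as hyperbolic sets [M2].

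A basic problem is to determine how expansivity restricts the topology of a closed manifold of positive dimension. In particular, can the manifold be simply connected? The following was known.

* Expansive surface homeomorphisms are conjugate to Anosov or pseudo-Anosov maps, and $S^2$ has none (Hiraide [H], Lewowicz [L]). The case of $S^3$ is open [A2].
* If a manifold of dimension $n=3$ or $4$ carries a quasi-Anosov diffeomorphism that is not Anosov, its fundamental group contains $\mathbb Z^n$ (J. Rodriguez Hertz, Ures and Vieitez [RUV]).
* Franks and Robinson [FR] built a quasi-Anosov diffeomorphism of $\mathbb T^3\#\mathbb T^3$. Fisher and J. Rodriguez Hertz [FH] solved Hirsch's problem of describing the closed manifolds that are hyperbolic sets in dimension three. The orientable ones are connected sums of at least one torus and copies of $S^1\times S^2$.
* The standard examples in higher dimensions are the known Anosov, pseudo-Anosov and Franks–Robinson maps and their products (see [P]). All live on manifolds with infinite fundamental group. To my knowledge, no example with finite fundamental group was known.

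We show that in high dimensions there is no restriction on the fundamental group.

**Theorem A.** *Let $n\geq7$ and let $\Gamma$ be a finitely presented group, or let $n=6$ and let $\Gamma$ be free of finite rank $\geq 0$. There is a closed connected parallelizable $n$-manifold with fundamental group $\Gamma$ that carries a $C^\infty$ quasi-Anosov diffeomorphism.*

*In particular, for every $n\ge6$ there is a closed simply connected $n$-manifold that admits an expansive homeomorphism and occurs as a hyperbolic set.*

The same method gives a negative answer to a question in [P, §3.1]: does an expansive homeomorphism minimize entropy in its isotopy class?

**Theorem B.** *Each manifold constructed for Theorem A has an isotopy class containing quasi-Anosov diffeomorphisms of arbitrarily large topological entropy.*

Our maps are not Anosov. We do not settle the case of spheres, or the simply connected case in dimensions $3$, $4$ and $5$.

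**Method.** The strategy is that of Artigue [A1]. He makes the recurrent part of a surface map continuum-wise expansive using derived-from-Anosov (DA) attractors. He then puts the stable and unstable sets in general position by twists supported in small wandering discs.

We prove a differentiable version of the second step (§2), with Gromov's corrugations [G] in place of twists. It yields true expansivity and reduces the problem to homotopy theory. We apply it to a twisted product of Franks–Robinson doubles (§§3–4), after reducing the fundamental group by surgery (§5). The use of a matrix with $\det(A-I)=\pm1$ for this purpose comes from Cappell and Shaneson [CS].

## 2. An h-principle

Let $f$ be a $C^\infty$ diffeomorphism of a closed $n$-manifold $M$. A *cocycle* over $f$ is a continuous vector bundle automorphism $F$ of $TM$ covering $f$. Let $E^s$ and $E^u$ be the sets of vectors with bounded forward and backward $F$-orbit, respectively. We call $F$ *quasi-hyperbolic* if $E^s\cap E^u$ is the zero section. The next lemma is classical (cf. [M2]).

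**Lemma 2.1.** *Quasi-hyperbolicity is an open condition. It implies that $E^s$ and $E^u$ are closed in $TM$.*

*Proof.* If $F$ is quasi-hyperbolic, compactness gives $N$ such that $\max_{|k|\le N}|F^kv|>2|v|$ for all $v\ne0$. This condition is open and excludes bounded nonzero orbits.

For $v\in E^s$, it forces $\sup_{k\ge0}|F^kv|$ to be attained at some $k<N$. So $E^s=\{v:|F^kv|\le C|v|\ \forall k\ge0\}$ for some constant $C$, and this set is closed. The argument for $E^u$ is the same. ∎

We call $f$ *ordered* if there are finitely many disjoint compact invariant hyperbolic sets $\Lambda_i$, of stable dimensions $s_i$, with the following property. Every orbit outside $\Lambda=\bigcup\Lambda_i$ converges backward to some $\Lambda_j$ and forward to some $\Lambda_i$ with $s_i<s_j$. The sets $\Lambda_i$ are the *pieces*.

The pieces form a Morse decomposition. By Conley's theory (see [Ak, Ch. 3]) there is therefore a continuous function $L$ with
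$$L=s_i\ \text{ on }\Lambda_i,\qquad L\circ f<L\ \text{ off }\Lambda.\tag{1}$$
Conversely, (1) implies the stated property of orbits, after merging pieces of equal stable dimension.

**Theorem 2.2.** *Let $f$ be ordered. Suppose that $Df$ is homotopic to a quasi-hyperbolic cocycle $F$, through cocycles over $f$ that equal $Df$ on $\Lambda$. Then there are quasi-Anosov diffeomorphisms arbitrarily $C^0$-close to $f$ that are isotopic to $f$, equal $f$ near $\Lambda$, and satisfy (1).*

The proof rests on a local statement.

**Lemma 2.3.** *Let $U\subset\mathbb R^n$ be open. Let $E,E'\subset U\times\mathbb R^n$ be closed sets whose fibres are subspaces with $\dim E(x)+\dim E'(x)\le n-1$. Let $v:U\to\mathbb R^n$ be continuous and compactly supported, with $v_1>-1$ and*
$$(I+v(x)\,dx_1)E(x)\cap E'(x)=0\quad\text{for all }x.$$
*Then there is a diffeomorphism $h$ of $U$ such that $Dh\,E(x)\cap E'(h(x))=0$ for all $x$. It can be chosen arbitrarily $C^0$-close to the identity and isotopic to it with compact support.*

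*Proof.* Put
$$\Omega_x=\{w:\ w_1>-1,\ (I+w\,dx_1)E(x)\cap E'(x)=0\}.$$
The set $\Omega=\bigcup_x\{x\}\times\Omega_x$ is open and contains the graph of $v$.

If $E(x)\subset\ker dx_1$, then $\Omega_x$ is the whole half-space. Otherwise write $E(x)=E_0\oplus\mathbb Re$ with $E_0\subset\ker dx_1$ and $dx_1(e)=1$. Then $E_0\cap E'(x)=0$, and the excluded vectors are those with $e+w\in E_0+E'(x)$. They lie in an affine subspace of codimension at least two. In both cases $\Omega_x$ is connected and dense in the half-space.

We can therefore cover $\operatorname{supp}v$ by open sets $U_1,\dots,U_k\subset U$ with the following data: a vector $w^j$, and paths $c_j^\pm(x,\cdot):[0,1]\to\Omega_x$ from $v(x)$ to $\pm w^j$, continuous in $x\in U_j$. Take a partition of unity $\rho_0,\dots,\rho_k$ with $\rho_0=0$ on $\operatorname{supp}v$ and $\rho_j$ compactly supported in $U_j$ for $j\ge1$. Take cutoffs $\chi_j$, compactly supported in $U_j$ and equal to $1$ on $\operatorname{supp}\rho_j$.

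For small $\varepsilon$, define a loop $\gamma(x,\cdot):\mathbb R/\mathbb Z\to\Omega_x$ based at $v(x)$ as follows. For each $j$ and each sign in turn, the loop

* runs along $s\mapsto c_j^\pm(x,\chi_j(x)s)$ in time $\varepsilon$ (this path is constant if $x\notin U_j$);
* waits for time $(1-4k\varepsilon)\rho_j(x)/2$;
* returns in time $\varepsilon$.

Finally it waits at $v(x)$ for time $(1-4k\varepsilon)\rho_0(x)$.

The family $\gamma$ is continuous, vanishes for $x$ outside a compact set, and has mean $O(\varepsilon)$. Over each compact subset of $U$, its values lie in a compact subset of $\Omega$ independent of $\varepsilon$. After smoothing and subtracting the mean, we may thus assume that $\gamma$ is smooth with mean zero. Set
$$h(x)=x+\frac1N\int_0^{Nx_1}\gamma(x,s)\,ds .$$
Then $h=\mathrm{id}+O(1/N)$ and $Dh=I+\gamma(x,Nx_1)\,dx_1+O(1/N)$.

For large $N$, each map $\mathrm{id}+t(h-\mathrm{id})$ with $0\le t\le1$ is a local diffeomorphism of $\mathbb R^n$ equal to the identity off a compact subset of $U$. Hence it is a diffeomorphism. The condition $TE(x)\cap E'(x')=0$ is open in $(x,x',T)\in U\times U\times GL_n$. So $h$ has the required property for large $N$. ∎

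*Proof of Theorem 2.2.* Write the homotopy as $Df\circ G_t$, where $G_t$ covers the identity and $G_0=I$. Replace $G_t$ by $I+\chi(G_t-I)$, where $\chi$ vanishes near $\Lambda$ and equals $1$ outside a small neighbourhood of $\Lambda$. By Lemma 2.1, we may thus assume that $G_t=I$ outside a compact set $K\subset M\setminus\Lambda$. Write $F=Df\circ G$.

Cover $K$ by finitely many coordinate balls $U$ with closures disjoint from $\Lambda$ and with
$$\max_{f(\overline U)}L<\min_{\overline U}L.\tag{2}$$

Subdividing the homotopy writes $G$ as a product of automorphisms close to $I$. A partition of unity splits each of these into factors close to $I$, each supported in one ball. Changing one column of the matrix at a time splits these further. We obtain
$$G=S_1\cdots S_m,$$
where each $S_j$ has the form $I+v\,dx_l$ in one of the balls, with $v$ compactly supported and $v_l>-1$.

We construct $f_0=f,f_1,\dots,f_m$, satisfying (1) and (2), such that $F_j=Df_j\,S_{j+1}\cdots S_m$ is quasi-hyperbolic. Then $f_m$ is the required map.

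Suppose $f_{j-1}$ is given, and let $E^s,E^u$ belong to $F_{j-1}$. These sets are closed and invariant, and on $\Lambda$ they are the hyperbolic bundles. Consider a point $x\notin\Lambda$ whose orbit runs from stable dimension $s'$ to stable dimension $s<s'$. Taking limits along the orbit gives $\dim E^s(x)\le s$ and $\dim E^u(x)\le n-s'$. The sum is at most $n-1$.

Let $U$ be the ball supporting $S_j$, and put $S'=S_{j+1}\cdots S_m$. Apply Lemma 2.3 to $E=S'E^u$ and $E'=S_jS'E^s$, which satisfy $S_jE\cap E'=0$. Set $f_j=f_{j-1}\circ h$, with $h$ so close to the identity that (1) and (2) persist.

An orbit meets $U$ at most once, and $F_j=F_{j-1}$ off $U$. So a vector $\xi$ at $x\in U$ has bounded $F_j$-orbit exactly when $\xi\in E^u(x)$ and $Dh\,S'\xi\in E'(h(x))$. This forces $\xi=0$. Orbits missing $U$ are unchanged. ∎

### A criterion

A *triangular group* is the group of matrices with positive diagonal that are upper triangular for some fixed ordering of the indices. It is convex.

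A positive continuous function on a compact invariant set is *contracting* if its logarithm has negative integral for every invariant probability measure. It is *expanding* if all these integrals are positive. Its products along orbits then decay, respectively grow, uniformly exponentially.

Suppose that $Df$ is triangular in a continuous frame over such a set, and that each diagonal entry is contracting or expanding. Then the set is hyperbolic, since rescaling the frame makes the off-diagonal entries arbitrarily small.

A *framing* of an ordered map $f$ consists of a continuous frame $e$ of $TM$ and a homotopy $H_s:M\to GL_n$ from $H_0=I$ to the matrix $H_1$ of $Df$ in this frame. We require that on each piece $\Lambda_i$:

* all $H_s$ take values in one triangular group $T_i$;
* each diagonal entry of $H_1$ is contracting or expanding.

**Proposition 2.4.** *An ordered map with a framing satisfies the hypothesis of Theorem 2.2.*

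*Proof.* We may change the frame on each $\Lambda_i$ by any constant $Q_i\in GL_n^+$. Indeed, choose $Q^t:M\to GL_n^+$, constant on each piece, with $Q^0=I$ and $Q^1|_{\Lambda_i}=Q_i$. For the frame $eQ^1$, use the homotopy $Q^t(fx)^{-1}Q^t(x)$ followed by $Q^1(fx)^{-1}H_s(x)Q^1(x)$.

Using signed permutations, arrange that the contracting entries on $\Lambda_i$ are the first $s_i$. Extend the diagonal part of $H_1|_\Lambda$ to a positive diagonal matrix function $D$ on $M$.

The cocycle $D$ is quasi-hyperbolic. To see this, take an orbit running from $\Lambda_j$ to $\Lambda_i$, where $s_i\le s_j$. The $l$-th coordinate grows forward if $l>s_i$, and grows backward if $l\le s_j$. Every $l$ satisfies one of these.

Now rescale the frame, using diagonal $Q_i$, so that $H_1|_\Lambda$ is very close to $D|_\Lambda$. Extend $H_1|_\Lambda$ to a matrix function $F$ close to $D$. It is quasi-hyperbolic by Lemma 2.1.

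Join $H_1$ to $I$ by $H$, then $I$ to $D$ and $D$ to $F$ linearly. Write this path as $H_1G_t$. On $\Lambda_i$, the path $G_t$ is a loop in $T_i$ based at $I$. Since $T_i$ is homeomorphic to a Euclidean space, these loops extend to a continuous family of based loops $P_t(x)$ on $M$, constant away from $\Lambda$. The homotopy $H_1G_tP_t^{-1}$ is stationary on $\Lambda$. ∎

## 3. The building block

Fix $d\ge3$ and $m\ge1$. The polynomial
$$x(x-1)\prod_{i=1}^{d-2}(x-4i)+(-1)^d(1-2x)$$
alternates in sign at $0,1,2,6,10,\dots,4d-6$. Its companion matrix $A\in SL_d(\mathbb Z)$ therefore has distinct positive eigenvalues, exactly one of them less than $1$. Also $\det(A-I)=\pm1$.

**The DA map.** In eigencoordinates $(x,\zeta)\in\mathbb R\times\mathbb R^{d-1}$ near $0\in\mathbb T^d$, the map $A$ is the time-one map of $\dot x=-\lambda x$, $\dot\zeta=B\zeta$. Here $\lambda>0$ and $B$ is positive diagonal. Replace the first equation by
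$$\dot x=v(x,\zeta)=\lambda x\,\bigl(2\beta(|x|)\beta(|\zeta|)-1\bigr).$$
The cutoff $\beta$ equals $1$ near $0$, has small support, and satisfies $\beta'<0$ where $0<\beta<1$. We obtain a diffeomorphism $f_0$ of $\mathbb T^d$, isotopic to $A$, that preserves the constant coordinate flag. The origin is a source. Let $V$ be its basin of repulsion.

Suppose $\partial_xv\ge0$ at $(x_0,\zeta_0)$. Then $\beta(|x_0|)\beta(|\zeta_0|)\ge\frac12$ and $\beta(|x_0|)>\frac12$. The set $\{|x|\le|x_0|,\ |\zeta|\le|\zeta_0|\}$ is then backward invariant, and its backward orbits tend to $0$. It follows that the first diagonal entry of $Df_0$ is less than $1$ off $V$.

Extend the linear coordinates near $0$ equivariantly to an identification $V\cong\mathbb R^d$. There $f_0$ is the time-one map of $\dot x=\lambda x$, $\dot\zeta=B\zeta$, and the invariant flag is still the coordinate flag.

Modify the first equation on a compact subset of $V$. We require that, for small $\zeta$, its right side is independent of $\zeta$, has exactly the simple zeros
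$$\sigma_0<\kappa_1<\sigma_1<\dots<\kappa_m<\sigma_m,$$
and equals $\lambda(x-\sigma_j)$ near $\sigma_j$. The new map of $\mathbb T^d$ preserves the flag, and has sources $\sigma_j$ and saddles $\kappa_j$.

Every forward orbit in $Y^-=\mathbb T^d\setminus\{\sigma_0,\dots,\sigma_m\}$ converges to the compact set
$$\mathcal A=\mathbb T^d\setminus\bigcup_jW^u(\sigma_j)=(\mathbb T^d\setminus V)\cup\bigcup_jW^u(\kappa_j).$$
Invariant measures on $\mathcal A$ are carried by $(\mathbb T^d\setminus V)\cup\{\kappa_1,\dots,\kappa_m\}$. So the first diagonal entry is contracting on $\mathcal A$, and the others are expanding.

**The double.** The flow identifies the $j$-th *neck* $W^u(\sigma_j)\setminus\{\sigma_j\}$ with $S^{d-1}\times\mathbb R$, where $t=0$ is a small round sphere. Let $Y^+$ be a copy of $Y^-$ carrying the inverse map and the reversed flow. Let $\mathcal R\subset Y^+$ be the copy of $\mathcal A$. Glue corresponding necks by $(\omega,t)\sim(\omega,-t)$.

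This gives a diffeomorphism $f$ of the closed manifold $P=Y^-\cup Y^+$. All orbits outside $\mathcal A\cup\mathcal R$ run from $\mathcal R$, of stable dimension $d-1$, to $\mathcal A$, of stable dimension $1$.

The two copies of $V\cap Y^-$ form an open set $O$, on which $f$ is the time-one map of a complete flow. The two copies of the segment $(\sigma_0,\sigma_1)$ form an invariant circle $\Sigma\subset O$.

**Fundamental group.** With base point $\kappa_1$, van Kampen's theorem gives
$$\pi_1P=\mathbb Z^d*\mathbb Z^d*\langle\tau,c_1,\dots,c_{m-1}\rangle .$$
Here $\tau=[\Sigma]$, and the $c_j$ are loops in $O$ avoiding neck $0$. The second torus is joined to the base point by the invariant arc of $\Sigma$ through neck $1$. The map $f_*$ acts as $A$ and $A^{-1}$ on the two copies of $\mathbb Z^d$, and fixes the free generators.

**Frames.** On each neck, the transition between the constant frames of $Y^-$ and $Y^+$ is homotopic to the map $S^{d-1}\to O(d)$ sending $\omega$ to the reflection in $\omega^\perp$. This map is homotopic to a constant in $O(d+1)$, because $S^{d-1}$ contracts in $S^d$. For $d=3$ it is already homotopic to a constant in $O(3)$, because $\pi_2(O(3))=0$.

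Change the sign of one frame vector on $Y^+$. The two frames can then be patched across compact parts of the necks. The result is a frame of $TP\oplus\mathbb R$, or of $TP$ if $d=3$.

On a large compact part of the necks, let $H_s$ be the matrix of the derivative of the time-$s$ flow. Farther out, this matrix is triangular, and we interpolate convexly to $(1-s)I+sDf$. The result is a homotopy from $I$ to $Df$ (or to $Df\oplus1$). Near $\mathcal A\cup\mathcal R$ it is triangular on $TP$ and trivial on the extra summand.

## 4. A twisted product

Choose a finite presentation of $\Gamma$ with $r$ generators, without relators if $n=6$. Let $(P_1,f_1)$ be the block with $d=n-3$ and $m=1$. Let $(P_2,f_2)$ be the block with $d=3$ and $m=r+1$. Regard the relators as words in $c_1,\dots,c_r\in\pi_1P_2$.

Let $\tilde P_i$ be the infinite cyclic cover dual to the sphere in neck $0$, with deck generator $\tau_i$. Lift $f_i$ so that it preserves each lift of $Y_i^\pm$. This lift commutes with $\tau_i$.

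Choose a smooth function $u_i:\tilde P_i\to\mathbb R$ with $u_i\circ\tau_i=u_i+1$. We take it locally constant except over a compact part of neck $0$, where it is a monotone function of $t$ with $|du_i/dt|\le\frac12$. Then $|u_i\circ f_i^k-u_i|\le1$ for all $k$.

Consider the commuting maps
$$a=\tau_1\times f_2,\qquad b=f_1\times\tau_2$$
of $\tilde P_1\times\tilde P_2$. The element $a^kb^l$ changes the proper function $(u_1,u_2)$ by $(k,l)$, up to a bounded error. So this $\mathbb Z^2$-action is proper and cocompact, and it is free because $\mathbb Z^2$ has no torsion. Let $M$ be the quotient, a closed $n$-manifold, and let $f$ be the map induced by $f_1\times f_2$.

Each product $Y_1^\pm\times Y_2^\pm$ embeds equivariantly in $M$. Thus $f$ is ordered, with the following pieces.

| piece | stable dimension |
|---|---|
| $\Lambda^-=\mathcal A_1\times\mathcal A_2$ | $2$ |
| $\mathcal A_1\times\mathcal R_2$ | $3$ |
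| $\mathcal R_1\times\mathcal A_2$ | $n-3$ |
| $\Lambda^+=\mathcal R_1\times\mathcal R_2$ | $n-2$ |

The basin $W^-=Y_1^-\times Y_2^-$ of $\Lambda^-$ carries an invariant flag $\mathcal F^-$, the coordinate flag of $(x_1,x_2,\zeta^1,\zeta^2)$. Likewise $W^+=Y_1^+\times Y_2^+$ carries a flag $\mathcal F^+$.

**Lemma 4.1.** *The map $f$ has a framing $(e,H)$. Near $\Lambda^\pm$, the frame $e$ generates $\mathcal F^\pm$ in a suitable order, and $H_s$ lies in the corresponding triangular group $T^\pm$.*

*Proof.* A frame together with a homotopy from $I$ to $Df$ is the same thing as a continuous family of frames $e(x,s)$, $s\in\mathbb R$, satisfying
$$Df\,e(x,s+1)=e(fx,s).\tag{3}$$
The correspondence is $e(x,s)=e(x)H_s(x)^{-1}$ for $0\le s\le1$. Let $e^1$ and $e^2$ be the lifted families from §3, for $T\tilde P_1\oplus\mathbb R$ and $T\tilde P_2$.

The maps $a$, $b$ and $c(x,y,s)=(f_1x,f_2y,s-1)$ generate a free proper action on $\tilde P_1\times\tilde P_2\times\mathbb R$. A partition of unity on the quotient gives a continuous function $(r_1,r_2)$ that changes by $(0,-1)$ under $a$, by $(-1,0)$ under $b$, and by $(-1,-1)$ under $c$.

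The pair $\bigl(e^1(x,r_1),e^2(y,r_2)\bigr)$ is invariant under this action. Identify the extra summand $\mathbb R$ with the line spanned by the first vector of $e^2$. Then $e^1$ and the last two vectors of $e^2$ form a family of frames of $TM$ satisfying (3).

On a compact neighbourhood of one lift of a piece, $r_1$ and $r_2$ are bounded for $s\in[0,1]$. So near that piece, these frames generate the invariant flags of both factors. The diagonal entries of $Df$ differ from those of the factors only by coboundaries. ∎

**Fundamental group.** Put $K_i=\pi_1\tilde P_i$. Lift $a$ and $b$ to the universal cover, using the lifts of $f_i$ that fix the base points. The lifted maps still commute, so
$$\pi_1M=(K_1\times K_2)\rtimes\langle a,b\rangle.$$
On each $K_i$, one of $a,b$ acts as conjugation by $\tau_i$, and the other acts as $(f_i)_*$.

The group $K_i$ is the free product of the conjugates of $\mathbb Z^d*\mathbb Z^d*\langle c_1,\dots,c_{m-1}\rangle$ by powers of $\tau_i$. Killing $a$ and $b$ identifies these conjugates. It also kills both copies of $\mathbb Z^d$, because $A-I$ is invertible over $\mathbb Z$. What remains is the free group on $c_1,\dots,c_r$. Therefore
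$$\pi_1M/\langle\!\langle a,\ b,\ \text{relators}\rangle\!\rangle\cong\Gamma.\tag{4}$$

### Flow boxes

Let $\mathcal B=S^1\times\mathbb R^{n-2}\times\mathbb R$, with coordinates $(\theta,z,t)$. Put
$$C^-=\{\theta=0,\ |z|\le1,\ t\ge-1\},\qquad C^+=\{\theta=\pi,\ |z|\le1,\ t\le1\}.$$
From now on $B=B_1\oplus B_2$.

**Lemma 4.2.** *There are disjoint open embeddings of $\mathcal B$ in $M\setminus\Lambda$ whose core circles represent $a$, $b$ and the relators. In each of them $f(\theta,z,t)=(\theta,z,t+1)$, and the following hold.*

1. *The sets $\{\theta=0\}$ and $\{\theta=\pi\}$ lie in $W^-\cap W^+$. Near $C^-$, the flag $\mathcal F^-$ is the coordinate flag of $(\theta,t,e^{tB}z)$. Near $C^+$, the flag $\mathcal F^+$ is the coordinate flag of $(\theta,t,e^{-tB}z)$.*
2. *The set $C^\pm$ and its $t$-translates by at most $1$ lie in the neighbourhood of $\Lambda^\pm$ given by Lemma 4.1.*
3. *In the boxes of $a$ and $b$, we have $\{\cos\theta\ge0\}\subset W^-$ and $\{\cos\theta\le0\}\subset W^+$.*
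4. *In the box of a relator, every orbit runs from stable dimension at least $n-3$ to stable dimension at most $3$.*

*Proof. Cross-sections.* In neck $0$ of $P_1$, take a thin open tube $Z=\Delta\times\mathbb R$ around the ray $\{x<\sigma_0,\ \zeta=0\}$, where $\Delta$ is a disc. Its orbits leave compact subsets of $O_1$ uniformly in both time directions. So $\overline Z=\overline\Delta\times\mathbb R$ is closed in $O_1$. It misses $\Sigma_1$.

Fix a lift of $Z$ and a lift $N$ of a neck of $P_2$. With tildes denoting full preimages, the sets
$$U_b=(Z\times\tilde O_2)/\langle b\rangle,\qquad U_a=\bigl(\widetilde{O_1\setminus\overline Z}\times N\bigr)/\langle a\rangle$$
are disjoint and open in $M$. On both, $f$ is the time-one map of the product flow.

Let $t_i$ be the neck coordinates. The functions $t_1-u_2$ on $U_b$ and $t_2-u_1$ on $U_a$ are well defined, and increase along the flow at rate at least $\frac12$. So each of $U_a,U_b$ is the product of a cross-section with $\mathbb R$.

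The cross-section of $U_b$ is $\Delta\times O_2$. In it, $\{\text{centre}\}\times\Sigma_2$ represents $b$, and loops in $O_2$ represent the relators. Similarly, $\Sigma_1$ times a ray $\{\zeta=0\}$ of $N$ gives a loop representing $a$. Property 4 holds throughout $U_b$, because the first coordinate lies in a neck.

*Charts.* In a product of two necks, use the linear coordinates $(x_i,\zeta^i)$ of $Y_i^-$ centred at the sources. Where $x_1x_2\ne0$, put
$$t=\lambda_2^{-1}\log|x_2|,\qquad\theta=\lambda_1^{-1}\log|x_1|-t,\qquad z=e^{-tB}(\zeta^1,\zeta^2).$$
In these coordinates the flow is $\partial_t$, and $\mathcal F^-$ has the form in property 1. The coordinates of $Y_i^+$ give the corresponding charts for $\mathcal F^+$. All these charts lie in $W^-\cap W^+$. The form of the flag is unchanged by translating $t$ or $\theta$, reversing $\theta$, or applying a diagonal linear map to $z$.

*Loops.* The loops for $a$ and $b$ contain segments of the $\theta$-axes of charts of both kinds. Each has just one point outside $W^+$ and one outside $W^-$, corresponding to $\kappa_1$ and its copy. Choose one chart segment in each of the two arcs between these points. We can then parametrize the loop so that these segments are at $\theta=0$ and $\theta=\pi$, and property 3 holds on it.

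Route each relator loop through one such segment of each kind. The cross-sections have dimension at least $5$, so all loops can be taken embedded and disjoint.

Their normal bundles are trivial, since $M$ is orientable. Choose thin tubular neighbourhoods whose coordinates agree with the charts near $\{\theta=0,\pi;\ |z|\le1\}$, up to the changes allowed above. Saturate them by the flow. Finally, choose the origin of $t$, depending on the point of the cross-section, far forward near $\theta=0$ and far backward near $\theta=\pi$. This gives property 2. ∎

## 5. Surgery: proof of Theorem A

We perform surgery on the core circles, keeping the map ordered and framed.

### 5.1. A local model

For $k=1,2$, consider $S^k\times\mathbb R^{n-k}$ with coordinates $(\theta,y)$, where $y=(z,t)$. Surgery on $S^k\times0$ produces $\mathbb R^{k+1}\times S^{n-k-1}$, with coordinates $(w,\omega)$. Away from the cores, the identification is $\theta=w/|w|$, $y=|w|\omega$.

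Let $\eta$ be the last coordinate of $\omega$, so that $\eta=t/|y|$ for $w\neq 0$. Let $\mathbf 1=(1,0,\dots,0)$. Let $q$ be the point with $w=\mathbf 1$, $\eta=-1$, and let $p$ be the point with $w=-\mathbf 1$, $\eta=1$.

We impose the following conditions on a vector field $X$. All are preserved by convex combinations.

* **(V1)** $X$ is tangent to the two planes $\eta=\pm1$, and $X\eta>0$ elsewhere.
* **(V2)** $X$ vanishes at $p$ and $q$. On the rest of $\{\eta=-1\}$ we have $X|w-\mathbf 1|^2<0$. On the rest of $\{\eta=1\}$ we have $X|w+\mathbf 1|^2>0$.
* **(V3)** $Xw_1\ge0$ on $\{w_1=0\}$.

The field $\dot w=\eta w+\mathbf 1$, $\dot\omega=\nabla\eta$ satisfies these conditions everywhere. The field $\partial_t$ satisfies them for $|w|>1$. Interpolating in $2\le|w|\le3$ gives a field $X$ equal to $\partial_t$ for $|w|\ge3$. Its zeros $q$ and $p$ are hyperbolic, with stable dimensions $k+1$ and $n-k-1$.

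For any field that satisfies (V1)–(V3) and equals $\partial_t$ on $|w|\ge3$, we have the following.

* Every half-orbit converges to $p$ or $q$, or eventually follows $\partial_t$ forever.
* The set $\{w_1\ge0\}$ is forward invariant.
* No nonconstant orbit has both limits in $\{p,q\}$. By (V1), such an orbit would run from $q$ to $p$, which (V3) forbids.

### 5.2. Adapting the model to the flags

For $k=1$, the point $q$ has the same stable dimension as $\Lambda^-$. We will have to merge its unstable manifold with $\Lambda^-$, so we adjust $X$ along it.

Let $\psi=\beta(|z|)\gamma(t)$. Here $\beta\ge0$ is nonincreasing, equals $1$ near $0$, and vanishes on $[1,\infty)$. The function $\gamma\ge0$ is supported in $(-\frac32,-\frac12)$ and equals $t+2$ near $t=-1$. Near $\theta=0$, define $X_q$ by
$$\dot\theta=-\psi\theta,\qquad\dot t=1-\psi,\qquad\dot z=\psi Bz.$$
With $\zeta=e^{tB}z$, we have $\dot\zeta=B\zeta$. So $X_q$ preserves the coordinate flag of $(\theta,t,\zeta)$.

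The point $q=(0,0,-1)$ is a zero of $X_q$. Its first two exponents in this flag equal $-1$, and the others are those of $B$. Its unstable manifold $W_q$ is locally $\{\theta=0,\ t=-1\}$. Since $\dot\zeta=B\zeta$, it is globally a graph over $\zeta\in\mathbb R^{n-2}$. Thus $W_q$ is a closed subset of $\mathcal B$ and a submanifold of codimension two. It meets $\{z=0\}$ only at $q$.

Along orbits $|z|$ does not decrease, so
$$\tfrac{d}{ds}(1-\psi)\ge-\beta\gamma'\,(1-\psi).$$
It follows that $0\le\psi\le1$ on $W_q$, and hence $W_q\subset C^-$. Moreover
$$|y|^3X_q\eta=(1-\psi)|z|^2-t\psi\,\langle z,Bz\rangle .$$
This is positive on $W_q\setminus\{q\}$, and also near $q$ when $z\ne0$. On the plane $z=0$, the linearization at $q$ is $-I$. So (V1) and (V2) hold on a neighbourhood of $W_q$, which we take disjoint from $\{w_1=0\}$. Also $X_q=\partial_t$ for $|y|\ge2$.

Let $X_p$ and $W_p\subset C^+$ be the images of $-X_q$ and $W_q$ under $(\theta,z,t)\mapsto(\theta+\pi,z,-t)$. Using a partition of unity, make $X$ equal to $X_q$ near $W_q$ and to $X_p$ near $W_p$. Conditions (V1)–(V3) persist, and now
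$$W^u(q)=W_q,\qquad W^s(p)=W_p.$$

### 5.3. The new map is ordered

In each box of Lemma 4.2 we perform two surgeries.

The first is on the core circle, with the field of §5.2.

The second corrects the Euler characteristic. Embed $S^2\times\mathbb R^{n-3}$ in a small ball of the cross-section near a point with $\theta=0$ and $|z|=4$. Its product with $\mathbb R$ lies in $W^-\cap W^+$ and misses all orbits affected by the first surgery. Insert the model with $k=2$ there, and call its zeros $q'$ and $p'$.

Let $M'$ be the resulting manifold. The circle surgeries kill the classes of the circles, and the $2$-sphere surgeries do not change the fundamental group. By (4), $\pi_1M'\cong\Gamma$.

Let $f'$ be the time-one map of the new field in each surgered box, and $f$ elsewhere. The changes are compactly supported in the boxes, so $f'$ is a diffeomorphism. Its pieces are:

* $\hat\Lambda^-=\Lambda^-\cup\bigcup W_q$ and $\hat\Lambda^+=\Lambda^+\cup\bigcup W_p$, with unions over all boxes;
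* the two middle pieces of $f$;
* the points $q'$ and $p'$, of stable dimensions $3$ and $n-3$.

The set $\hat\Lambda^-$ is compact, because a compact fundamental domain of $W_q\setminus\{q\}$ lies in the basin of $\Lambda^-$. The flag $\mathcal F^-$ is continuous and $Df'$-invariant on $\hat\Lambda^-$. Invariant measures on it are carried by $\Lambda^-$ and the points $q$. So the first two diagonal entries are contracting and the others are expanding. Thus $\hat\Lambda^-$ is hyperbolic of stable dimension $2$. Symmetrically, $\hat\Lambda^+$ is hyperbolic of stable dimension $n-2$.

We check the order condition on orbits outside the pieces. An orbit in a $k=2$ model comes from $\Lambda^+$ or goes to $\Lambda^-$. Its other limit is $q'$, $p'$ or the opposite extreme piece, so the condition holds.

An orbit in a $k=1$ model comes from $p$, or has the past of an $f$-orbit in the box. In either case it comes from stable dimension greater than $2$. Similarly, it goes to stable dimension less than $n-2$. So the condition holds if it comes from $\hat\Lambda^+$ or goes to $\hat\Lambda^-$. It remains to treat orbits that enter and leave along $\partial_t$.

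* In the boxes of $a$ and $b$, an orbit entering with $\cos\theta\le0$ comes from $\Lambda^+$. Any other orbit leaves with $\cos\theta\ge0$, by (V3), and so goes to $\Lambda^-$.
* In a relator box, the orbit runs from stable dimension at least $n-3$ to stable dimension at most $3$. Relators occur only for $n\ge7$, and then $n-3>3$.

Hence $f'$ is ordered.

### 5.4. The new map is framed

We treat one box at a time. Let $\mathcal B'$ be the surgered box.

**The frame.** Let $Y$ be the trace of the two surgeries. It is obtained from $M\times[0,1]$ by attaching a $2$-handle and a $3$-handle, along thin tubes disjoint from $W_q\cup W_p$. We extend the frame $(e,\partial_s)$ over $Y$, as in framed surgery [Mi].

The obstruction for the $3$-handle lies in $\pi_2(SO(n+1))=0$. The obstruction for the $2$-handle lies in $\pi_1(SO(n+1))=\mathbb Z/2$. If it is nonzero, reparametrize the box beforehand by $z\mapsto R(\theta)z$, where $R$ is an essential loop in $SO(n-2)$ equal to $I$ near $0$ and $\pi$. This removes the obstruction and preserves Lemma 4.2.

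In the resulting frame, the outward normal defines a map $\nu:\partial Y\to S^n$. By the Poincaré–Hopf theorem, its total degree is
$$\chi(Y)=\chi(M)+1-1=0,$$
since $M$ is parallelizable. The map $\nu$ is constant on $M\times0$, so it has degree zero on the new boundary component.

On that component, $\nu$ is constant outside a compact subset of the connected open set $\mathcal B'\setminus(W_q\cup W_p)$. By Hopf's degree theorem, it is homotopic to the constant map through a homotopy compactly supported in that set. Lifting this homotopy to $SO(n+1)$ rotates the frame until its last vector is normal to the boundary.

The other $n$ vectors form a frame $e'$ of the surgered manifold. It equals $e$ on $W_q\cup W_p$ and outside a compact subset of $\mathcal B'$. After a local deformation, $e'$ is an eigenbasis of the linearized field at $q'$ and at $p'$.

**The homotopy.** On the old box $\mathcal B$, let $N_s$ be the matrix, in the frame $e$, of the derivative of translation by $s$ in $t$. Both $H_s$ and $N_s$ run from $I$ to $Df$. By Lemma 4.2, both lie in $T^\pm$ on $C^\pm$.

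Consider the map from $\mathcal B$ to the based loop space of $GL_n$ given by $x\mapsto\bigl(H_s(x)^{-1}N_s(x)\bigr)_s$. Contract it on $C^\pm$ within $T^\pm$, and extend this deformation to $\mathcal B$. The map then factors through $\mathcal B/(C^-\cup C^+)$, which has the homotopy type of a connected graph. Since $\pi_2(GL_n)=0$, the factored map is null-homotopic as a based map.

So $H$ can be deformed to $N$ on $\mathcal B$, keeping the endpoints $s=0,1$ fixed and staying in $T^\pm$ on $C^\pm$. Cutting off this deformation, we may assume that $H=N$ on a prescribed compact subset of $\mathcal B$. Choose this subset so that its interior contains all orbit segments of time length $1$ meeting the region where the manifold, the field or the frame was changed.

On the corresponding part of $\mathcal B'$, let $H'_s$ be the matrix, in $e'$, of the derivative of the new time-$s$ flow. Elsewhere put $H'_s=H_s$. This is a continuous homotopy from $I$ to $Df'$. It is positive diagonal at $q'$ and $p'$. It lies in $T^-$ on $W_q$ and in $T^+$ on $W_p$, because $X_q$ and $X_p$ preserve the flags. It is unchanged on the old pieces.

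Thus $f'$ is ordered and framed. Proposition 2.4 and Theorem 2.2 give a quasi-Anosov diffeomorphism $g$ of the parallelizable manifold $M'$. This proves Theorem A. ∎

## 6. Entropy: proof of Theorem B

We insert a large horseshoe in the wandering set of $g^2$ and apply Theorem 2.2 again.

**A model region.** Let $\Omega$ be the open set of points whose $g$-orbits run from $\hat\Lambda^+$ to $\hat\Lambda^-$. By (1), $g$ acts freely and properly on $\Omega$. By stable manifold theory, $E^s$ and $E^u$ are continuous $2$-plane fields there. They are independent because $g$ is quasi-Anosov.

If $g$ is close enough to $f'$, some point $x$ is joined to $g(x)$ by a path in $\Omega$, close to a flow segment of $f'$. This gives a loop in $\Omega/g$, which we may take embedded. The preimage of a tubular neighbourhood is an open set $U\cong\mathbb R^n$ on which $g^2$ is conjugate to a translation. The bundles $E^s$ and $E^u$ are trivial on the double cover $U/g^2$ of that neighbourhood.

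Let $J$ be a positive diagonal hyperbolic matrix of size $n-2$, with exactly two contracting entries. For $K\ge2$, put
$$\mu(u,v,y)=\bigl(v,\ K(v^2+1)-u,\ Jy\bigr).$$
The planar factor preserves orientation and increases $v-u$ by at least $1$. Its orbit space is therefore an open annulus, so it is smoothly conjugate to a translation. The same is then true of $\mu$: substitute $y=J^tz$, where $t$ is the translation coordinate. We identify $(U,g^2)$ with $(\mathbb R^n,\mu)$.

**The horseshoe.** Choose $\psi$ supported in $(-2,2)$ such that $\phi(v)=v^2+1-\psi(v)$ has exactly $2k$ zeros, all simple. Let $\beta$ be a compactly supported cutoff equal to $1$ on $[-1,1]$. Define $g'$ by subtracting
$$K\psi(v)\,\beta(u/R)\,\beta(|y|)$$
from the second coordinate of $\mu$. For $R$ large relative to $K$, this is a diffeomorphism. It is isotopic to $g^2$ and equals $g^2$ off a compact set $S\subset U$.

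A bounded orbit in $U$ has $y=0$, and is given by a sequence $(v_j)$. Whenever $|v_j|\ge2$, we have $v_{j+1}+v_{j-1}=K(v_j^2+1)\ge4|v_j|$. So boundedness forces $|v_j|\le2$ for all $j$. Consequently
$$v_{j+1}+v_{j-1}=K\phi(v_j),\qquad|\phi(v_j)|\le4/K.$$

Take $K$ large; this is the anti-integrable limit of [AA]. Each $v_j$ is then close to a zero of $\phi$. The contraction principle, applied to $v_j=\phi^{-1}((v_{j+1}+v_{j-1})/K)$, gives exactly one orbit for each sequence of zeros. Since $|K\phi'(v_j)|$ is large, the cone criterion gives hyperbolicity.

The bounded orbits thus form a full shift on $2k$ symbols, of stable dimension $3$. Every half-orbit in $U$ converges to this set or eventually avoids $S$. Since $2<3<n-2$, the map $g'$ is ordered.

**The cocycle.** Let $\Pi^s$ be the plane field spanned by the two contracting $y$-directions. Let $\Pi^u$ be spanned by two expanding $y$-directions. The quotient $U/\mu$ is a homotopy circle, and the manifold of $4$-frames in $\mathbb R^n$ is simply connected for $n\ge6$. So there is a path $Q_t$ of automorphisms of $TU$, commuting with $D\mu$, such that
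$$Q_0=I,\qquad Q_1E^s=\Pi^s,\qquad Q_1E^u=\Pi^u.$$

Let $C\subset U$ be a compact set containing $S$ and all $\mu$-orbit segments from $S$ to $S$. Put $\hat Q_t(x)=Q_{t\chi(x)}(x)$, where $\chi$ is compactly supported in $U$ and equals $1$ near $C\cup\mu(C)$. Define
$$F_t=Dg'\ \text{ on }S,\qquad F_t=\hat Q_t\,Dg^2\,\hat Q_t^{-1}\ \text{ off }S.$$
This is a homotopy of cocycles over $g'$. It starts at $Dg'$ and is stationary on $C$ and on all pieces.

We claim that $F_1$ is quasi-hyperbolic. Along orbits missing $S$, it is conjugate to $Dg^2$. On the horseshoe it is hyperbolic. Along any other orbit, the $y$-component of a vector evolves by $J$ between visits to $S$.

Suppose a nonzero vector has a bounded $F_1$-orbit, and that its base orbit has a last visit to $S$. Just after that visit the vector lies in $\Pi^s$, so it has a nonzero contracting $y$-component. If there is no first visit, this component is unbounded in the past. If there is a first visit, the vector must lie in $\Pi^u$ there, which is impossible. The case of a first visit with no last visit is symmetric. This proves the claim.

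Theorem 2.2 now gives a quasi-Anosov diffeomorphism that is isotopic to $g^2$ and contains the horseshoe. Its entropy is at least $\log 2k$, and $k$ is arbitrary. ∎

## References

[A1] A. Artigue, *Generic surface homeomorphisms are almost continuum-wise expansive*, arXiv preprint, 2025.

[A2] A. Artigue, *An expansive homeomorphism of a 3-manifold with a local stable set that is not locally connected*, arXiv:1801.08803.

[AA] S. Aubry, G. Abramovici, *Chaotic trajectories in the standard map. The concept of anti-integrability*, Physica D 43 (1990).

[Ak] E. Akin, *The General Topology of Dynamical Systems*, AMS, 1993.

[CS] S. Cappell, J. Shaneson, *There exist inequivalent knots with the same complement*, Ann. of Math. 103 (1976).

[FH] T. Fisher, J. Rodriguez Hertz, *Quasi-Anosov diffeomorphisms of 3-manifolds*, arXiv:0709.0072.

[FR] J. Franks, C. Robinson, *A quasi-Anosov diffeomorphism that is not Anosov*, Trans. AMS 223 (1976).

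[G] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[H] K. Hiraide, *Expansive homeomorphisms of compact surfaces are pseudo-Anosov*, Osaka J. Math. 27 (1990).

[L] J. Lewowicz, *Expansive homeomorphisms of surfaces*, Bol. Soc. Brasil. Mat. 20 (1989).

[M1] R. Mañé, *Expansive diffeomorphisms*, Lecture Notes in Math. 468, Springer, 1975.

[M2] R. Mañé, *Quasi-Anosov diffeomorphisms and hyperbolic manifolds*, Trans. AMS 229 (1977).

[Mi] J. Milnor, *A procedure for killing homotopy groups of differentiable manifolds*, Proc. Sympos. Pure Math. 3, AMS, 1961.

[P] R. Potrie, *On the work of Jorge Lewowicz on expansive systems*, arXiv:1208.4394.

[RUV] J. Rodriguez Hertz, R. Ures, J. L. Vieitez, *On manifolds supporting quasi Anosov diffeomorphisms*, arXiv:math/0110123.
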